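\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\mat}{mat}
\DeclareMathOperator{\tr}{tr}

\title[Degrees, components and representation type]{Degrees of irreducible morphisms, Auslander-Reiten components and finite representation type of artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16G60, 16G70, 16G20}

\begin{document}

\begin{abstract}
We prove that a connected artin algebra is of finite representation type if and only if its Auslander-Reiten quiver has finitely many components. This is a conjecture of Auslander, Reiten and Smal\o, which was known for algebras over perfect fields. We also extend to all artin algebras the characterization of finite representation type by degrees of irreducible morphisms. The main step is a proof of the second Brauer-Thrall conjecture for every artin algebra with infinite residue field. It is deduced from the corresponding statement for vector space categories, which we prove using gradings, coverings and root systems.
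\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be a connected artin algebra. We regard it as an algebra over a commutative local artin ring $R$ with residue field $k$. Let $\rad$ be the radical of the category $\md A$ of finitely generated right $A$-modules. Following Liu \cite{L92}, the \emph{left degree} of an irreducible morphism $f\colon X\to Y$ is the least $n$ for which some $g\colon Z\to X$ in $\rad^n\setminus\rad^{n+1}$ satisfies $fg\in\rad^{n+2}$. It is infinite if there is no such $n$. The \emph{right degree} is dual. Chaio, Le Meur and Trepode \cite{CLT11} showed that finitely many of these numbers decide whether $A$ is of finite representation type, when $R$ is an algebraically closed field. They later treated perfect fields \cite{CLT19}. For artin algebras, Chaio and Liu \cite{CL13} gave a related criterion in terms of the depth of morphisms.

The criterion of \cite{CLT11} was proposed as an approach to the conjecture that an algebra with connected Auslander-Reiten quiver is of finite representation type. Auslander, Reiten and Smal\o\ conjectured more \cite[Conjecture (3), p.~409]{ARS}: \emph{the Auslander-Reiten quiver of an artin algebra of infinite representation type has infinitely many components}. Chang and Tang \cite{CT26} recently proved this for algebras over perfect fields. Our main theorem proves it in general, and frees the degree criterion from any hypothesis on $R$.

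\begin{Thm}\label{A}
The following conditions are equivalent for a connected artin algebra $A$.
\begin{enumerate}[(a)]
\item $A$ is of finite representation type.
\item $\rad P\to P$ has finite right degree for every non-simple indecomposable projective $P$.
\item $I\to I/\soc I$ has finite left degree for every non-simple indecomposable injective $I$.
\item Every irreducible epimorphism with indecomposable domain or codomain has finite left degree.
\item Every irreducible monomorphism with indecomposable domain or codomain has finite right degree.
\item The Auslander-Reiten quiver of $A$ is connected.
\item The Auslander-Reiten quiver of $A$ has finitely many components.
\end{enumerate}
If they fail, the number of components is exactly $\max(\aleph_0,|k|)$.
\end{Thm}

The proof in \cite{CT26} starts from a one-parameter family of modules supplied by the second Brauer-Thrall theorem. After the work of Nazarova and Roiter \cite{NR}, that theorem was established over algebraically closed fields by Bautista and Bongartz, using \cite{BGRS}; see \cite{Bo13} for the history and \cite{BPS} for perfect fields. To our knowledge it was open for imperfect fields and for artin algebras containing no field. Most of this text is devoted to proving it.

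\begin{Thm}\label{B}
Let $A$ be of infinite representation type.
\begin{enumerate}[(a)]
\item If $k$ is infinite, there are infinitely many $d$ such that $A$ has infinitely many indecomposable modules of length $d$.
\item For any $k$, there are infinitely many indecomposables in $\md A$ of one and the same endolength, and $A$ has a generic module.
\end{enumerate}
\end{Thm}

Theorem \ref{B} is reduced to a statement on vector space categories, which we present as \emph{systems} (see \ref{systems}). A system is \emph{discrete} if it has finitely many representations in each dimension.

\begin{Thm}\label{C}
A discrete system over a separably closed field is of finite type.
\end{Thm}

Our proof uses neither the classical Brauer-Thrall theorem nor the multiplicative basis theorem. We lift each indecomposable representation to a covering in which its endomorphisms form a field. If its support there is large, then the Tits form is positive semidefinite on a large ball. The classification of root systems gives a long zigzag in this ball, and a long zigzag gives an infinite family.

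Several ingredients adapt earlier ideas. The passage to vector space categories goes back to \cite{NR}. Over an algebraically closed field, the local structure in Section \ref{s2} is that found by Roiter and Sergeichuk \cite{RS} for systems of finite type, and the flows in \ref{poset} resemble their weight functions. The proof of \ref{zigzag} is the cleaving technique of \cite{BGRS}, and \ref{knit} follows the separation argument of Bautista and Larri\'on \cite{BL}. The induction in \ref{line} is Belitskii's reduction \cite{Se}. The use of large primes in Section \ref{s6} is due to Chang and Tang. A neighbouring conjecture of \cite{ARS}, on composition factors, was recently settled in \cite{CCWX,LZ}; the proof in \cite{LZ} also relies on weakly positive forms of matrix problems.

Section \ref{s1} introduces systems. Section \ref{s2} constructs a positive grading, and Section \ref{s3} uses coverings to prove Theorem \ref{C}. Section \ref{s4} deduces Theorem \ref{B}. Section \ref{s5} deals with degrees, and Section \ref{s6} counts components and proves Theorem \ref{A}.

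\section{Preliminaries}\label{s1}

\subsection{Notations on modules}
We use the basic theory of \cite{ARS} freely. Objects are counted up to isomorphism. \emph{Source} and \emph{sink} maps are minimal left and minimal right almost split morphisms, $\tau$ is the Auslander-Reiten translation, and $\Gamma(A)$ is the Auslander-Reiten quiver, which is locally finite. The \emph{endolength} of a module is its length over its endomorphism ring. A \emph{generic} module is an indecomposable module of infinite length and finite endolength.

\subsection{Systems and their spaces}\label{systems}
Until the end of Section \ref{s3}, the field $k$ is separably closed. Thus every finite dimensional division $k$-algebra is a purely inseparable field extension, and the tensor product of two of them is local.

A \emph{system} $\Sigma=(K,M,B)$ consists of a finite extension $K$ of $k$, a finite family $M=(M^j)_j$ of finite dimensional $K$-vector spaces, and a $k$-subalgebra $B$ of $\prod_j\End_K(M^j)$. The indices $j$ are the \emph{peaks}. A \emph{space} $(V,U)$ consists of finite dimensional $K$-vector spaces $V=(V_j)_j$ and a $B$-submodule $U$ of $V\otimes M=\bigoplus_jV_j\otimes_KM^j$. A morphism is a family $g$ of $K$-linear maps with $(g\otimes1)U\subseteq U'$. We call $\Sigma$ \emph{discrete} if there are finitely many spaces for each $V$, and of \emph{finite type} if there are finitely many indecomposable spaces.

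By Morita equivalence we assume that $B$ is basic. We fix a complete set of primitive orthogonal idempotents $e_x$ and call the indices $x$ \emph{points}. We write $J=\rad B$, $B_x=e_xBe_x$ and $M_x=e_xM$. Each of the following operations replaces the category of spaces by a full subcategory, and so preserves discreteness:
\begin{itemize}
\item enlarging $B$;
\item replacing $M$ by a subquotient $M'/M''$ as a $K$-$B$-bimodule (take the spaces with $V\otimes M''\subseteq U\subseteq V\otimes M'$);
\item \emph{truncating} to $(K,eM,eBe)$ for an idempotent $e$ (send $U$ to $BU$).
\end{itemize}

Given peaks $1,\dots,r$, the \emph{stacked} system $\Sigma^+$ has the single peak $\bigoplus_jM^j$ and the algebra $B+\sum_{i<j}\Hom_K(M^i,M^j)$.

\begin{lem}\label{stack}
$\Sigma$ is discrete, or of finite type, if and only if so is $\Sigma^+$. Consequently, if $M$ is a discrete system with one peak, filtered by sub-bimodules, then the system whose peaks are the factors of the filtration is discrete.
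\end{lem}
\begin{proof}
After splitting off summands with $U=0$, we may consider only spaces of \emph{full support}: those for which $U\subseteq V'\otimes M$ forces $V'=V$. Given such a space of $\Sigma^+$, let $V_{\le i}$ be the least subspace of $V$ such that the projection of $U$ to $V\otimes(M^1\oplus\dots\oplus M^i)$ has coefficients in $V_{\le i}$. Then
\[
\bigoplus_iV_{\le i-1}\otimes M^i\subseteq U\subseteq\bigoplus_iV_{\le i}\otimes M^i .
\]
So $U$ is the preimage of a space of $\Sigma$ of full support on $(V_{\le i}/V_{\le i-1})_i$. This is a bijection on isomorphism classes, compatible with direct sums. For the last assertion, split the filtration over $K$. The stacked system of the factors is then an enlargement of the given one.
\end{proof}

\subsection{The Tits form}
Let $\mat\Sigma$ be the category of triples $N=(V,P,u)$ with $P$ a finitely generated projective $B$-module and $u\in\Hom_B(P,V\otimes M)$. Taking the image of $u$ gives a bijection from its indecomposables, other than the $(0,Be_x,0)$, to the indecomposable spaces. This is a category of prinjective modules, so it has source maps, sink maps and almost split sequences \cite{PS}. Its indecomposable projectives are the $(V,0,0)$ with $\dim_KV=1$ and the objects
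\[
P_x=(M_x^*,Be_x,u),\qquad u\colon Be_x\hookrightarrow\textstyle\bigoplus_j\Hom_K(e_xM^j,M^j)=M_x^*\otimes M .
\]
We have $\Hom(P_x,N)=e_xP$. The \emph{dimension vector} $v$ of $N$ lists the $\dim_KV_j$ and the multiplicities of the $Be_x$ in $P$. The \emph{Tits form} is
\[
q(v)=\dim_k\End_KV+\dim_k\End_BP-\dim_k\Hom_B(P,V\otimes M).
\]
Clearly $q(v)\le\dim_k\End N$.

\begin{lem}\label{tits}
If $\Sigma$ is discrete, then $q(v)>0$ for all non-zero real vectors $v\ge0$. In particular, $q$ is below a given bound on only finitely many integral vectors $v\geq0$.
\end{lem}
\begin{proof}
Let $v$ be integral. The group $\Aut V\times\Aut P$ has finitely many orbits on $\Hom_B(P,V\otimes M)$. As $k$ is infinite, one of them is Zariski dense. The scalars of $k$ act trivially, so $q(v)>0$. To conclude, note that the minimum of a rational quadratic form on the standard simplex is attained at a rational point.
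\end{proof}

\subsection{Systems defined by functors}
Let $\mathcal W$ be a Hom-finite Krull-Schmidt category with a basic additive generator $W_0$. Let $G=(G_j)_j$ be a finite family of linear functors from $\mathcal W$ to finite dimensional $K$-vector spaces. A \emph{$G$-triple} $(T,W,\iota)$ consists of $W\in\mathcal W$ and $K$-linear maps $\iota_j\colon T_j\to G_jW$, with $T_j$ finite dimensional. Let $\Sigma_G$ be the system with $M=GW_0$ and with $B$ the image of $\End W_0$. To a triple we attach the space
\[
V=T^*,\qquad U=\{Gf\circ\iota\mid f\colon W\to W_0\}\subseteq\Hom_K(T,M)=V\otimes M .
\]

\begin{lem}\label{functor}
This contravariant functor is full and dense. It induces a bijection between indecomposable triples with $T\neq0$ and indecomposable spaces. In such a triple, $W$ is a direct summand of $W_0^{\,n}$ with $n=\dim_kU$.
\end{lem}
\begin{proof}
A basis of a given $U$ defines a triple $(T,W_0^n,\iota)$ with space $(V,U)$. If $\alpha\colon T\to T'$ satisfies $U'\alpha\subseteq U$, embed $W'$ as a summand of a power of $W_0$. The components of $\iota'\alpha$ lie in $U$, so $\iota'\alpha=G\beta\circ\iota$ for some $\beta$. This proves fullness. The morphisms sent to zero are those vanishing on $T$, and between indecomposable triples with $T\ne0$ they are radical. The remaining assertions follow.
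\end{proof}

\section{Discrete systems with one peak}\label{s2}

In this section $\Sigma=(K,M,B)$ is discrete and has one peak. Our aim is to construct a positive grading when $K=k$.

\begin{lem}\label{local}
Each point $x$ is of one of the following kinds.
\begin{enumerate}[(a)]
\item \emph{Small}: $M_x=K$ and $B_x$ is a subfield of index $2$ or $3$.
\item \emph{Big}: $M_x=B_x$ is a field of degree $2$ or $3$ over $K$.
\item \emph{Ordinary}: $M_x$ has a basis $m_1,\dots,m_n$ with $n\le3$, and some $t\in B_x$ satisfies $tm_i=m_{i+1}$, $tm_n=0$. Let $N_x$ consist of the $K$-linear maps sending each $m_i$ into the span of the later ones. Then either $B_x=K+N_x$, or $n=3$ and
\[
B_x=\{\alpha+\delta(\alpha)E_x+\beta t+\gamma t^2\mid\alpha,\beta,\gamma\in K\}
\]
for some map $\delta\colon K\to K$. Here $E_x$ sends $m_1$ to $m_2$ and kills $m_2,m_3$.
\end{enumerate}
\end{lem}
\begin{proof}
Truncate to $x$. Let $L$ be the residue field of $B_x$, let $F=KL$, and set $a=[F:K]$, $b=[F:L]$. The $K\otimes_kB_x$-module $M_x$ has a composition series with $n$ factors, all isomorphic to $F$. By \ref{stack} they form a discrete system with $n$ peaks and algebra $L$. Its Tits form at $(a,\dots,a;2)$ is $[L:k](4-nab)$. Hence $nab\le3$, and if $ab>1$ we obtain (a) or (b).

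Let $L=K$, so that $B_x\subseteq K+N_x$ for a basis adapted to the series. On a subquotient of dimension two the radical of $B_x$ acts non-trivially, since otherwise $q(1;1)=0$ there. So some $t\in\rad B_x$ has $t^{n-1}\neq0$, and we take $m_i=t^{i-1}m_1$. Now $Kt^{n-1}=B_xt^{n-1}\subseteq B_x$, which settles $n\le2$. If $n=3$, then $\rad B_x/Kt^2$ is a non-zero $K$-subspace of the plane $N_x/Kt^2$. This gives the two cases.
\end{proof}

An ordinary point with $n=3$ is \emph{triadic}. In the second case of (c) it is \emph{tight}, and it is \emph{twisted} if moreover $\delta\ne0$. The commutator of $\alpha+\delta(\alpha)E_x$ with $t$ is $-\delta(\alpha)t^2$. So a tight point is not twisted if the centre of $B_x$ maps onto the residue field.

The basis vectors of the ordinary points are called \emph{elements}. They form a poset $\Omega$, where $m\le n$ means $n\in KBm$. It is partitioned into the points, which are chains. We write $E_{m,n}$ for the matrix unit sending $m$ to $n$. If an element of $B$ has a non-zero entry at $(m,n)$, then $m\le n$.

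In a finite poset partitioned into points, a \emph{zigzag} is a sequence of pairs $(a_1,b_1),(a_2,b_2),\dots$ such that $a_l\neq b_l$ lie in the same point and $b_l$ is incomparable with $a_{l+1}$.

\begin{lem}\label{zigzag}
The zigzags of $\Omega$ have bounded length. No zigzag of length at least two starts and ends in triadic points. In particular, the elements of triadic points are pairwise comparable.
\end{lem}
\begin{proof}
Truncate to the ordinary points. Then enlarge $B$ to the $K$-span of the $e_x$ and of the $E_{m,n}$ with $m<n$. A zigzag in which a pair is repeated, or one joining two triadic points, gives a quiver $Q$ of type $\widetilde{\mathbb A}$ or $\widetilde{\mathbb D}$, in which every vertex is a source or a sink, with the following labelling. Each source $i$ is labelled by a point $x(i)$. The arrows $\alpha$ starting at $i$ are labelled by distinct elements $m_\alpha$ of $x(i)$. The labels of the arrows ending at a given sink are pairwise incomparable.

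For a representation $L$ of $Q$ over $K$, define $\widehat L\in\mat\Sigma$ by
\[
V=\bigoplus_{j\text{ sink}}L_j,\qquad P=\bigoplus_{i\text{ source}}Be_{x(i)}\otimes_KL_i,\qquad
u(e_{x(i)}\otimes\xi)=\sum_{\alpha\colon i\to j}L_\alpha(\xi)\otimes m_\alpha .
\]
Let $(g,\varphi)\colon\widehat L\to\widehat N$ be a morphism. Let $g_j\colon L_j\to N_j$ be the diagonal blocks of $g$, and $\varphi_i\colon L_i\to N_i$ those of $\varphi$ modulo the radical. For $\alpha\colon i\to j$ and $\xi\in L_i$, compare the components in $N_j\otimes m_\alpha$ of $(g\otimes1)u(e_{x(i)}\otimes\xi)$ and $u\varphi(e_{x(i)}\otimes\xi)$. The two conditions on the labels give $g_jL_\alpha=N_\alpha\varphi_i$.

Hence $\Hom(L,N)\to\Hom(\widehat L,\widehat N)$ has a retraction, which is natural in $L$. Take for $L$ the regular representation. Then $N$ is a direct summand of the finite dimensional $KQ$-module $\Hom(\widehat L,\widehat N)$, which depends only on $\widehat N$. By discreteness, $Q$ has finitely many indecomposable representations in each dimension. This is false for a Euclidean quiver over an infinite field.
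\end{proof}

\begin{lem}\label{links}
Assume that there is no small point.
\begin{enumerate}[(a)]
\item $J$ is stable under $K$, and under multiplication on either side by $E_x$ for every tight point $x$.
\item The relations $m<n$ of $\Omega$ are partitioned into blocks $\beta$ so that the part of $J$ between ordinary points is $\bigoplus_\beta J_\beta$, where $0\ne J_\beta\subseteq\bigoplus_{(m,n)\in\beta}KE_{m,n}$. A block with more than one relation is called a \emph{link}. A link has two or three relations, and $J_\beta$ is then a hyperplane containing no matrix unit. The relations of a link have distinct sources, in one point, and distinct targets, in one point.
\end{enumerate}
\end{lem}
\begin{proof}
Inside one point, use \ref{local}; the only link is the support of $t$ when the point is tight. If $a$ is big and $x$ is ordinary, then $\Hom_K(M_a,M_x)$ is a uniserial $B_x$-$B_a$-bimodule. So for some $i$ we have $e_xBe_a=\Hom_K(M_a,t^iM_x)$, and dually for some $i$ we have $e_aBe_x=\Hom_K(M_x/t^iM_x,M_a)$. Thus (a) holds for the parts of $J$ involving big points.

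Let $x\ne y$ be ordinary, with bases $(m_i)$, $(n_j)$ and shift operators $t$, $s$. Put $Q=e_yBe_x$ and $\rho_j=\max\{i\mid m_i<n_j\}$, with $\rho_j=0$ if there is no such $i$, and $\rho_0=0$. The $j$-th rows of the elements of $Q$ form a $B_x$-submodule of $M_x^*$, namely the span of $m_1^*,\dots,m_{\rho_j}^*$. Call $(m_i,n_j)$ a \emph{corner} if $i=\rho_j>\rho_{j-1}$. We first observe:
\begin{equation}\label{diag}
\text{if $\rho=(1,2,3)$, the diagonals of the elements of $Q$ span $k$-dimension $d>[K:k]$.}
\end{equation}
Indeed, the spans of $\{m_l,n_l\mid l\ge i\}$ filter $M_x\oplus M_y$ by sub-bimodules. On the resulting system with three peaks, $q(1,1,1;1,1)=d-[K:k]$.

We claim that $KE_{m,n}\subseteq Q$ for every relation $m<n$ from $x$ to $y$ that is not a corner. Suppose first that $N_yQ\subseteq Q$. This gives the claim for $(m_i,n_j)$ with $i\le\rho_{j-1}$. The remaining relations satisfy $\rho_{j-1}<i<\rho_j$. They occur in at most one row, since $\rho_j\le3$, and are therefore supplied by $Qt$. This proves the claim if $y$ is not tight. By symmetry it holds if $x$ is not tight.

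Let both points be tight. We must show that $Q$ contains $KE_{m_i,n_2}$ for $i\le\rho_1$, for then $N_yQ\subseteq Q$. This is trivial if $\rho_1=0$, and follows from $sQ+s^2Q\subseteq Q$ if $\rho_1=\rho_2$.

If $(\rho_1,\rho_2)=(2,3)$, then $n_1<m_3$ by \ref{zigzag}. So $e_xBe_y$ is non-zero, and it contains a non-zero multiple of $E_{n_1,m_3}$. Composing with $Q$ gives an element of $B_x$ of rank one that does not kill $m_2$. This is impossible, as $x$ is tight.

Finally let $1=\rho_1<\rho_2$, and suppose $KE_{m_1,n_2}\not\subseteq Q$. Then $\{b\in Q\mid bt=0\}=KE_{m_1,n_3}$, so $\dim_kQ\le3[K:k]$. If $\rho_2=\rho_3$, then $Qt^{\rho_2-1}$ is killed by $t$ and has a non-zero second row, a contradiction. So $\rho=(1,2,3)$. But $sQ$ has zero diagonal and dimension at least $2[K:k]$, which contradicts \eqref{diag}. The claim is proved.

The claim gives $N_yQ+QN_x\subseteq Q$, hence $KQ=Q$ and (a). So $Q$ is the direct sum of the lines in the claim and of a subspace supported on the at most three corners. Split this subspace as far as possible along the corners. By \eqref{diag}, a block of three corners is not a line. This gives (b).
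\end{proof}

In a poset partitioned into points, call two covering relations \emph{parallel} if their sources lie in one point and their targets lie in one point. Given a function $\deg$, the \emph{length} of a relation $a<b$ is $\deg b-\deg a$.

\begin{lem}\label{poset}
Let a finite poset be partitioned into chains, and assume that its zigzags have bounded length. Then it has a strictly increasing rational valued function for which parallel covers have equal lengths.
\end{lem}
\begin{proof}
Suppose not. By Gordan's theorem of the alternative, there are weights $w(e)$ on the covers, not all zero, such that
\begin{itemize}
\item $\sum_ew(e)\,\mathrm{length}(e)=0$ for every function $\deg$;
\item the sum of the weights over each class of parallel covers is non-negative.
\end{itemize}
Write $s(e)$ and $t(e)$ for the source and the target of $e$. Let $w(e)>0$, and take for $\deg$ the indicator function of $\{c\mid c>s(e)\}$. We find a cover $e'$ with $w(e')<0$, $t(e')>s(e)$ and $s(e')\not>s(e)$. As $e'$ is a cover, one of the following holds:
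\begin{enumerate}[(i)]
\item $s(e')$ and $s(e)$ are incomparable;
\item $s(e')=s(e)$, and $t(e')$ and $t(e)$ are incomparable.
\end{enumerate}
Moreover, $e'$ is parallel to a cover of positive weight. Since points are chains, distinct parallel covers have distinct sources and distinct targets. We obtain an infinite sequence $e_1,e_1',e_2,e_2',\dots$ of alternately positive and negative covers, where $e_l'$ is parallel to $e_{l+1}$ and step $l$, from $e_l$ to $e_l'$, is of type (i) or (ii).

Let $i<j$, and let all steps strictly between $i$ and $j$ be of type (ii). Then $s(e_i')$ and $s(e_j)$ lie in one point. They are distinct: otherwise $t(e_j)$ and $t(e_i')$ would be incomparable, and the pairs $(t(e_l'),t(e_{l+1}))$, $i\le l<j$, could be repeated to form an infinite zigzag. As the poset is finite, it follows that infinitely many steps are of type (i). For consecutive such steps $i<j$, the pairs $(s(e_i'),s(e_j))$ form an infinite zigzag. This is a contradiction.
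\end{proof}

A \emph{grading} of a system is a $\mathbb Z$-grading of the $M^j$ for which $B$ is a graded subalgebra and the $e_x$ have degree zero.

\begin{prop}\label{positive}
If $K=k$, then $\Sigma$ has a grading in which every element is homogeneous, each $M_a$ with $a$ big lies in a single degree, and $J$ lies in positive degrees.
\end{prop}
\begin{proof}
It suffices to find a strictly increasing function $\deg\colon\Omega\to\mathbb Q$ for which the relations of each link have equal lengths. Indeed, the big points can be added to $\Omega$ as single elements, ordered by generation of sub-bimodules. The function extends to a strictly increasing one on this larger poset. After clearing denominators, \ref{links} and its proof show that $B$ is graded as required. We start with an observation.

($*$) \emph{Let $(c_0,c_r)$ belong to a link $\beta$, and let $c_0<c_1<\dots<c_r$ with $r\ge2$. Then each $(c_{l-1},c_l)$ belongs to a link of size two. The other relations of these links form a chain, whose ends form another relation of $\beta$.}

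To see this, choose $b_l\in J$ with a non-zero entry at $(c_{l-1},c_l)$ and at most one other non-zero entry, in the same block. The product $b_r\cdots b_1$ has a non-zero entry at $(c_0,c_r)$, hence a second one in $\beta$. So the second entries of the $b_l$ exist and concatenate. If some block had size three, the other choice of $b_l$ would break the concatenation. This proves ($*$).

In particular, in a link of size two either both relations are covers or neither is. Suppose that parallel covers in links of size two have equal lengths. Applying ($*$) to a saturated chain shows that a non-cover in a link has the same length as another non-cover in that link. So it is enough to give equal lengths to the covers in each link, and to deal with the links of size three that contain exactly one cover. We call these links \emph{exceptional}.

Let $\{e,e',e''\}$ be exceptional, with $e$ the cover. By ($*$), there is an order isomorphism $c\mapsto c^*$ from the interior of $e'$ to the interior of $e''$, where $c^*\neq c$ lies in the point of $c$. These interiors are chains: incomparable $c,d$ would give the infinite zigzag $(c,c^*),(d^*,d),(c,c^*),\dots$ Subdivide the cover $e$ by a copy of the interior of $e'$, and add each new element to the point of the element that it copies. Doing so for all exceptional links gives a poset $\widetilde\Omega\supseteq\Omega$.

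Call a point of $\widetilde\Omega$ \emph{heavy} if it has at least three elements. An element $d$ of a heavy point either belongs to a triadic point of $\Omega$, or lies in an interval $[a,b]$ of $\widetilde\Omega$ which is a chain and whose ends belong to triadic points. In the second case, anything incomparable with $d$ is incomparable with $a$ or with $b$. Hence a zigzag joining two heavy points through points that are not heavy gives a zigzag of $\Omega$ joining two triadic points. This is excluded by \ref{zigzag}. For the same reason, elements of heavy points are pairwise comparable.

So the points of $\widetilde\Omega$ are chains and its zigzags have bounded length. Apply \ref{poset} to $\widetilde\Omega$. The covers of non-exceptional links have not been subdivided. In an exceptional link, $e$ and $e'$ now consist of parallel covers. The restriction of $\deg$ to $\Omega$ is therefore as required.
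\end{proof}

\section{Coverings of discrete systems}\label{s3}

Until \ref{split}, we assume $K=k$. A \emph{graded space} of a graded system is a space $(V,U)$ with $V$ graded and $U$ homogeneous.

\begin{lem}\label{gradable}
Every space of a discrete graded system admits a grading.
\end{lem}
\begin{proof}
Let $\lambda\in k^\times$ act on $M$ by $\lambda^d$ in degree $d$. This normalizes $B$, so $k^\times$ permutes the finitely many classes of spaces on $V$. Let $\omega$ bound the differences of degrees in $M$. The stabilizer of the class of $(V,U)$ is infinite, so it contains some $\lambda$ of order greater than $\omega\dim V$. Choose $g\in\Aut V$ such that $\theta=g\otimes\lambda$ preserves $U$.

As $k$ is separably closed, the primary components $V_\mu$ of $g$ are indexed by its eigenvalues $\mu\in\bar k$. Join $\mu$ and $\mu'$ when $\mu'=\mu\lambda^d$ with $|d|\le\omega$. By the choice of $\lambda$, the exponents $d$ sum to zero along every cycle. So there are integers $n(\mu)$ with $n(\mu')=n(\mu)+d$ for all such pairs. Put $V_\mu$ in degree $n(\mu)$. Then each primary component of $\theta$ lies in a single degree, and so $U$ is homogeneous.
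\end{proof}

Let $I$ be a finite set of pairs $(j,n)$, with $j$ a peak and $n\in\mathbb Z$. The graded spaces with $V$ concentrated in $I$ are the spaces of a system, which we call a \emph{covering}. Its peaks are the $(j,n)\in I$, and $M^{(j,n)}=M^j$ with degrees shifted by $n$. Its algebra is generated by $B$ and the projections onto the degrees. When the degree zero part of each $B_x$ is a field, the points are the pairs $(x,n)$ that occur.

Coverings of discrete systems are discrete. Indeed, let $f$ be an ungraded isomorphism between two indecomposable graded spaces. In a local ring we have $1=\sum_d(f^{-1})_{-d}f_d$, so some homogeneous component $f_d$ is an isomorphism.

We now fix a discrete system $\Sigma$ with one peak. An \emph{unfolding} of $\Sigma$ is a system obtained by taking a covering for the grading of \ref{positive}, followed by finitely many truncations and coverings for arbitrary gradings. The following properties of an unfolding $(k,M,B)$ hold after the first covering and are preserved afterwards.
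\begin{enumerate}[(U1)]
\item It is discrete, each $B_x$ is a field, and the relation $e_yBe_x\ne0$ between distinct points has no cycle.
\item Each non-zero $e_xM^j$ is a copy of the line spanned by an element of $\Omega$, or of $M_a$ for a big point $a$ of $\Sigma$. In the second case $j$ is the only peak with $e_xM^j\ne0$. In the first case $B_x=k$, and different peaks $j$ give different elements of one point of $\Sigma$.
\item For fixed $j$, different points give different elements or big points. If $x,y$ give elements $m<n$, then $e_yBe_x$ acts non-trivially on $M^j$.
\end{enumerate}
The \emph{graph} of an unfolding has the peaks and points as vertices, with an edge between $j$ and $x$ when $e_xM^j\ne0$. Its valencies and the coefficients of $q$ are bounded in terms of $\Sigma$. Vertices at distance greater than two are orthogonal for $q$.

In any grading of an unfolding, each $e_xM^j$ lies in a single degree. The grading is \emph{trivial} if this degree equals $h(x)-h(j)$ for some function $h$ on the vertices. A space is \emph{sincere} if every $V_j$ is non-zero and every point occurs in the top of $U$.

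\begin{lem}\label{tower}
For every indecomposable space $(V,U)$ of $\Sigma$, there is an unfolding having only trivial gradings and a sincere indecomposable space of dimension $\dim V$.
\end{lem}
\begin{proof}
Grade $(V,U)$ by \ref{gradable}. Take the covering on the support of $V$, and truncate to the points in the top of $U$. This gives an unfolding with a sincere indecomposable space of dimension $\dim V$. The number of vertices of such an unfolding is bounded in terms of $\dim V$. Choose one with as many vertices as possible and, subject to this, with $\dim M$ as small as possible.

Given a grading of it, repeat the construction. Above each vertex $i$ there is at least one new vertex, hence exactly one, say $(i,h(i))$. The new module is the sum of those $e_xM^j$ that have degree $h(x)-h(j)$. By minimality the grading is trivial.
\end{proof}

A \emph{path} in $\mat\Sigma'$ is a sequence of non-zero non-isomorphisms between indecomposables. We call $N$ a \emph{predecessor} of $N'$ if there is a path from $N$ to $N'$, possibly of length zero.

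\begin{prop}\label{knit}
Let $\Sigma'$ be an unfolding having only trivial gradings. Then $\mat\Sigma'$ has finitely many indecomposables and no cyclic path, and $\dim\End N\le3$ for every indecomposable $N$.
\end{prop}
\begin{proof}
We use induction on the number of points. Let $z$ be a point with $e_zBe_x=0$ for all $x\neq z$, and let $\Sigma_z$ be the truncation by $1-e_z$. Then $\mat\Sigma_z$ consists of the $(V,P,u)$ with $e_zP=0$. Let $R_z\in\mat\Sigma_z$ correspond to the space $(M_z^*,Je_z)$. Every non-isomorphism from an indecomposable to $P_z$ factors through $R_z\to P_z$.

\emph{Step 1: the induction hypothesis applies to $\Sigma_z$.} Fix a grading of $\Sigma_z$. If $B_z=k$, any grading of the space $(M_z^*,Je_z)$ induces a grading of $M_z$ that extends the given grading to $\Sigma'$. One exists by \ref{gradable}. If $B_z\ne k$, we extend by putting $M_z$ in degree zero, using (U2). So all gradings of $\Sigma_z$ are trivial.

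\emph{Step 2: no indecomposable summand of $R_z$ is a proper predecessor of another in $\mat\Sigma_z$.} Let $B_z=k$. Give $\Sigma_z$ the zero grading, put one summand of $R_z$ in degree one, and the others in degree zero. The extended grading of $\Sigma'$ is trivial. So distinct summands are supported on distinct connected components of the graph of $\Sigma_z$. If $B_z\ne k$, the endomorphism algebra of $(M_z^*,Je_z)$ acts faithfully and irreducibly on $M_z^*$. It is therefore simple, and all summands are isomorphic.

\emph{Step 3.} Let $N'$ be a predecessor in $\mat\Sigma_z$ of a summand $R'$ of $R_z$. Let $f\colon N\to N'$ be non-zero, with $N\in\mat\Sigma'$ indecomposable. We show that $N\in\mat\Sigma_z$. Write $N=(V,P^0\oplus(Be_z)^m,u)$ with $e_zP^0=0$. Replacing $Be_z$ by the projective cover of $Je_z$ gives $N^0\in\mat\Sigma_z$, with morphisms $\rho\colon R_z^m\to N^0$ and $N^0\to N$. For $N''\in\mat\Sigma_z$ we have
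\[
\Hom(N,N'')=\{g\colon N^0\to N''\mid g\rho=0\}.
\]
Some indecomposable summand $N_1$ of $N^0$ is not killed by $f$, so it is a predecessor of $R'$. If it is a proper one, then $\Hom(R_z,N_1)=0$ by Step 2. The projection $N^0\to N_1$ then factors through $N$, so $N\cong N_1$. Otherwise $N_1\to N'$ is an isomorphism, as there is no cycle, and $N\cong N'$.

\emph{Step 4.} Let $\mathcal P$ be the set of indecomposables of $\mat\Sigma'$ that have finitely many predecessors, none of them on a cycle. By Step 3, $P_z\in\mathcal P$ for every $z$ as above. By (U1), every $P_x$ is a predecessor of such a $P_z$. So $\mathcal P$ contains all indecomposable projectives.

If $N\in\mathcal P$ and $N\to N'$ is irreducible, then $N'\in\mathcal P$. We prove this by induction on the number of predecessors of $N$. We may assume that $N'$ is not projective. Then $\tau N'$ is a proper predecessor of $N$. So all summands of the middle term of the almost split sequence ending at $N'$ lie in $\mathcal P$, and hence so does $N'$.

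For $N\in\mathcal P$, the algebra $\End N$ is a field, isomorphic to $\End\tau N$ if $N$ is not projective. So it is isomorphic to $k$ or to some $B_x$, and $q$ is at most $3$ on the dimension vector of $N$. By \ref{tits} and discreteness, $\mathcal P$ is finite. Any indecomposable $N$ receives a non-zero morphism from a projective. If $N\notin\mathcal P$, factoring it repeatedly through source maps gives arbitrarily long paths in $\mathcal P$, which is impossible.
\end{proof}

\begin{prop}\label{thin}
Consider the unfoldings with connected graph that have a vector $v$ with positive integral coordinates and $q(v)\le3$. Their numbers of vertices are bounded.
\end{prop}
\begin{proof}
Let $(\ ,\ )$ be the symmetric bilinear form with $(y,y)=2q(y)$, and identify vertices with basis vectors. For vertices $i,j$, the integer $(i,j)$ is divisible by $q(i)\in\{1,2,3\}$. Fix a large integer $r$. Call a ball of radius $r$ in the graph \emph{good} if $(v,i)=0$ for all its vertices $i$, and $q$ is positive semidefinite on their span.

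If a ball is not good, there is a real vector $\varepsilon$ supported on it, with coordinates in $[-1,1]$, such that $q(v+\varepsilon)\le q(v)-c$. Here $c>0$ depends only on $r$ and $\Sigma$. Indeed, if $(v,i)\ne0$, take $\varepsilon=\pm i/2$. Otherwise take a negative direction, and note that only finitely many forms occur on balls of radius $r$. For balls whose centres are at mutual distances greater than $2r+2$, these decreases add up. By \ref{tits}, at most $3/c$ such balls fail to be good. So, if the graph is large enough, there is a good ball containing a geodesic of length $r$ from its centre $o$.

Divide the span of this ball by the radical of $q$, and let $\alpha_i$ be the image of $i$. By \ref{tits},
\begin{equation}\label{cone}
\text{no non-trivial non-negative combination of the $\alpha_i$ vanishes.}
\end{equation}
The reflections in the $\alpha_i$ preserve the lattice that these span. So the $\alpha_i$ generate a finite crystallographic root system, possibly non-reduced. It is irreducible because the ball is connected. Its rank exceeds $8$, because every third vertex of the geodesic gives mutually orthogonal roots. By the classification \cite[VI.4]{Bou}, there are orthogonal vectors $\varepsilon_a$ of equal length such that each $\alpha_i$ has the form $\pm\varepsilon_a\pm\varepsilon_b$, $\pm\varepsilon_a$ or $\pm2\varepsilon_a$.

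Two vertices whose roots involve a common $\varepsilon_a$ are at distance at most four. This is clear if the roots are not orthogonal. Otherwise both have the form $\pm\varepsilon_a\pm\varepsilon_b$. By irreducibility some $\alpha_l$ involves exactly one of $\varepsilon_a,\varepsilon_b$, and it is orthogonal to neither root.

Write $\sum_iv_i\alpha_i=\sum_ac_a\varepsilon_a$, summing over the ball. This vector is orthogonal to $\alpha_i$ when $i$ is within distance $r-2$ of $o$. By \eqref{cone}, the root of $o$ or of one of its neighbours involves two indices. We may write it as $\beta_1=\varepsilon_0-\varepsilon_1$. Then $c_0=c_1$. The substitution $(\varepsilon_0,\varepsilon_1)\mapsto(-\varepsilon_1,-\varepsilon_0)$ allows us to assume $c_0\ge0$.

Suppose that we have found, among the $\alpha_i$, roots $\beta_l=\varepsilon_{l-1}-\varepsilon_l$ for $1\le l\le s$, with $4s+3\le r$. Then $c_s=c_0\ge0$. As all $v_i$ are positive, some $\gamma=\alpha_i$ has a positive coefficient at $\varepsilon_s$. If $\gamma$ involves a new index, we name it so that $\gamma=\varepsilon_s-\varepsilon_{s+1}$ and continue. The case $\gamma=\varepsilon_s-\varepsilon_l$ with $l<s$ contradicts \eqref{cone}. There remain $\gamma=\varepsilon_s+\varepsilon_l$, $\varepsilon_s$ and $2\varepsilon_s$. In these cases $c_0=0$, and $\varepsilon_0+\varepsilon_1$ is a non-negative combination of the $\alpha_i$. We then make the above substitution and start again. By \eqref{cone} we cannot stop in this way a second time.

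So we reach some $s$ with $4s+3>r$. Consecutive $\beta_l$ have negative product, so the corresponding vertices form a path, alternating between peaks and points. Non-consecutive $\beta_l$ are orthogonal. By (U2), an interior point of the path gives two distinct elements of one point of $\Sigma$. By (U3), two successive points give incomparable elements at their common peak. Thus $\Omega$ has a zigzag of length at least $(s-3)/2$. For large $r$ this contradicts \ref{zigzag}.
\end{proof}

\begin{cor}\label{split}
A discrete system $(K,M,B)$ with one peak and $K\subseteq B$ is of finite type.
\end{cor}
\begin{proof}
Replace $k$ by $K$. Given an indecomposable space $(V,U)$, take an unfolding and a sincere space as in \ref{tower}. The graph is connected. By \ref{knit}, the dimension vector $v$ of that space satisfies $q(v)\le3$. By \ref{thin}, only finitely many forms $q$ occur, and hence only finitely many $v$ by \ref{tits}. So $\dim V$ is bounded, and discreteness concludes.
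\end{proof}

It remains to remove small and twisted points. Both are phenomena of imperfect fields.

\begin{proof}[Proof of Theorem \ref{C}]
By \ref{stack} it suffices to treat systems with one peak. Take a counterexample $(K,M,B)$ with $[K:k]$ minimal and, subject to this, with as few points as possible.

Suppose that $x$ is small. The category $\mathcal W$ of spaces of the truncation by $1-e_x$ has finitely many indecomposables. For $W=(V,U)\in\mathcal W$ put
\[
GW=\{u\in V\otimes M_x\mid(1-e_x)Bu\subseteq U\}/e_xBU .
\]
This is a vector space over the field $B_x$. The spaces of our system are the $G$-triples with $\iota$ injective. The only other indecomposable triple is $(B_x,0,0)$. By \ref{functor}, $\Sigma_G$ is a counterexample over $B_x$, contrary to the minimality of $[K:k]$. So there is no small point.

Let $\Theta$ be the set of twisted points. By \ref{links}, the algebra $B'=KB$ equals $B\oplus\bigoplus_{x\in\Theta}KE_x$, and $J$ is an ideal of $B'$. By \ref{split}, the category $\mathcal W$ of $B'$-spaces has finitely many indecomposables. In particular $\Theta\neq\emptyset$. For $W=(V,U')\in\mathcal W$ and $x\in\Theta$ put
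\[
G_xW=\{u\in V\otimes M_x\mid Ju\subseteq U'\}/e_xU'.
\]
This is a vector space over $B_x/\rad B_x\cong K$, on which $E_x$ acts linearly. For a $B$-space $(V,U)$, the largest $B'$-submodule of $U$ is
\[
U'=\{u\in U\mid E_xu\in U\text{ for all }x\in\Theta\}.
\]
It contains $JU$. Setting $T_x=e_xU/e_xU'$ identifies the $B$-spaces with the $G$-triples for which every $E_x\iota_x$ is injective. We show that these triples again come from a system.

Let $\tr\colon\End_K(M_x)\to k$ be the trace followed by a non-zero $k$-linear form on $K$. Define the $B$-space $I_x$ by
\[
V=M_x^*,\qquad U=\{w\in\Hom_K(M_x,M)\mid\tr(bw)=0\text{ for all }b\in e_xB\}.
\]
Here $T_x=B_x^\perp/(B_x+KE_x)^\perp$ is a line over $K$, and $T_y=0$ for $y\ne x$ by \ref{links}(a). Right multiplications by $B_x$ are endomorphisms of $I_x$. They induce a $k$-algebra map $K\to\End_K(T_x)$, hence all scalars on $T_x$. The morphisms from any $(V,U)$ to $I_x$ correspond to the $k$-linear forms on $(V\otimes M_x)/e_xU$. If $u\in e_xU\setminus U'$, some such form does not vanish on $E_xu$, and the corresponding morphism does not kill the class of $u$ in $T_x$. So the maps $T_x\to K$ induced by morphisms to $I_x$ form a $K$-subspace that separates vectors. That is, every linear form on $T_x$ is induced by a morphism.

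Conversely, if every linear form on $T_x$ extends to a morphism from a triple to $I_x$, then $E_x\iota_x$ is injective, since this holds for $I_x$. The space of $\Sigma_G$ attached to $I_x$ is given by a sub-bimodule $N^x\subseteq G_xW_0$. By \ref{functor}, our triples correspond to the spaces of $\Sigma_G$ that contain $V_x\otimes N^x$ for all $x$. Hence the quotient $\Sigma_1$ of $\Sigma_G$ by $(N^x)_x$ is discrete and not of finite type. The same holds for $\Sigma_1^+$.

The algebra of $\Sigma_1$ is a quotient of $\End W_0$, so its centre contains a field isomorphic to $K$. Hence $\Sigma_1^+$ has no small point. A tight point $y$ of $\Sigma_1^+$ is supported on a single peak of $\Sigma_1$, since otherwise stacking would add two independent maps of rank one to its local algebra. So that local algebra is unchanged by stacking, and its centre maps onto its residue field. Thus $y$ is not twisted. The algebra of $\Sigma_1^+$ therefore contains the scalars $K$, which contradicts \ref{split}.
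\end{proof}

\section{One-parameter families}\label{s4}

We return to the artin $R$-algebra $A$.

\begin{prop}\label{sepclosed}
Let $k$ be separably closed. If $A$ has finitely many modules of each length, then it is of finite representation type.
\end{prop}
\begin{proof}
Suppose not. We may assume that $A$ is basic and that its proper quotients are of finite representation type. Let $I\subseteq\rad A$ be a minimal two-sided ideal. Then $I=eIe'$ for primitive idempotents $e,e'$, and $I$ is a simple bimodule over the corresponding residue fields $L$ and $K$. Let $S$ be the top of $e'A$.

Let $\mathcal H$ be the category of representations $X\otimes_LI\to V$ of this bimodule. For $E\in\md A$ put
\[
\Phi E=(Ee/\{m\mid mI=0\},\,EI)\in\mathcal H .
\]
It has no simple summand. A representation $(L^n,V)$ without simple summands is $\Phi((eA)^n/Y)$, where $Y$ is the kernel of $I^n\to V$. So the system $(K,I^*,L)$ is discrete, and $\dim_LI\cdot\dim_KI\le3$ by \ref{local}. By \cite{DR}, $\mathcal H$ has finitely many indecomposables, their endomorphism rings are division rings, and the non-simple ones $N_1,\dots,N_r$ can be ordered so that
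\[
\Hom(N_i,N_j)=0=\Ext^1(N_j,N_i)\qquad\text{for }j<i .
\]
Let $\mathcal C_i$ consist of the $E$ with $\Phi E\in\add(N_1\oplus\dots\oplus N_i)$. Then $\mathcal C_0=\md A/I$ and $\mathcal C_r=\md A$. Take the least $i$ such that $\mathcal C_i$ has infinitely many indecomposables. Write $N_i=N=(N',N'')$ and $D=\End N$.

Consider exact sequences $\xi\colon0\to V\to E\to X\to0$ with $V\in\add S$ and $X\in\mathcal C_{i-1}$. Let $\Psi\xi\in\mathcal H$ consist of $V$ and the image of $\{m\in Ee\mid mI\subseteq V\}$ in $\Hom_K(I,V)$. If $\Psi\xi\in\add N$, then $V\subseteq EI$, and there is an exact sequence $0\to\Psi\xi\to\Phi E\to\Phi X\to0$. It splits, so $E\in\mathcal C_i$ and $\Psi\xi$ is the trace of $N$ in $\Phi E$. Conversely, for $E\in\mathcal C_i$ the second component of this trace is such a submodule $V$. Hence $\mathcal C_i$ is equivalent to the category of sequences $\xi$ with $\Psi\xi\in\add N$.

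Up to a square-zero ideal of morphisms, the sequences $\xi$ are the triples $(V^*,X,\xi)$ for the functor $G=\Ext^1_A(-,S)$ on $\mathcal C_{i-1}^{\mathrm{op}}$. Write $\Sigma_G=(K,M,B)$, and let $a$ be the point given by $eA/I$. Then $M_a=\Hom_K(I,K)$, and the space $(V,U)$ attached to $\xi$ satisfies $(e_aU,V)=\Psi\xi$. Put
\[
U^-=BN',\qquad U^+=\{u\in N''\otimes_KM\mid e_aBu\subseteq N'\}.
\]
These are $D$-$B$-bimodules. A space has $(e_aU,V)=T\otimes_DN$ exactly when $T\otimes_DU^-\subseteq U\subseteq T\otimes_DU^+$. Morphisms between such spaces are morphisms in $\mathcal H$, so they come from $D$-linear maps of the $T$. Thus these spaces are those of the system defined by $D$ and $U^+/U^-$. By \ref{functor}, this system is discrete and not of finite type. This contradicts Theorem \ref{C}.
\end{proof}

We need infinite families that are parametrized by a line.

\begin{lem}\label{line}
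Let $k$ be separably closed. Let $E$ be an artin $R$-algebra, $N$ an $E$-bimodule of finite length over $R$, and $d\colon E\to N$ an $R$-derivation. Let $E^\times$ act on $N$ by $g\cdot n=(gn-d(g))g^{-1}$. If there are infinitely many orbits, then there are $n_0,n_1\in N$ and an integer $r$ such that each orbit contains $n_0+\lambda n_1$ for at most $r$ residue classes of $\lambda\in R$.
\end{lem}
\begin{proof}
Use induction on the length of $N$. Let $N'$ be a non-zero proper sub-bimodule. If $N/N'$ has infinitely many orbits, lift a line from it. Otherwise some coset $n+N'$ meets infinitely many orbits. Put $d'(g)=d(g)+ng-gn$ and $E'=\{g\mid d'(g)\in N'\}$. The orbits meet the coset in the orbits for $(E',N',d')$, and induction applies.

So let $N$ be simple. The restriction of $d$ to $\rad E$ is a bimodule map. It vanishes, since otherwise $1+\rad E$ acts transitively. So we may assume that $E$ is a semisimple $k$-algebra, with one or two simple factors, and that $E^\times$ is an algebraic group acting on the affine space $N$.

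Whenever there is no dense orbit over $\bar k$, Rosenlicht's theorem \cite{Ro} gives a non-constant invariant rational function. A line through two $k$-points where it takes distinct values is then as required. If $E$ has one factor, then $\dim N=\dim E$ and $k^\times$ acts trivially, so there is no dense orbit.

If $E$ has two factors, then $d$ is inner, and after a translation $d=0$. The orbits are now the representations, of a fixed dimension vector $w$, of a bimodule over two fields. If its Tits form satisfies $q(w')\le0$ for some $0\ne w'\le w$, there is no dense orbit for $w'$. We take a line for $w'$ and add a zero representation. Otherwise every indecomposable summand has $q>0$. Both vertices are sinks or sources, so the reflection functors of \cite{DR} reduce such a summand to a simple representation. It is therefore determined by its dimension vector, and there are finitely many orbits, contrary to the hypothesis.
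\end{proof}

Now let $k$ be arbitrary. Let $R^s$ be the strict henselization of $R$, that is, the union of its finite \'etale local extensions. It is a local artin ring, free over $R$, whose residue field is the separable closure of $k$. Given $f,g\colon P_1\to P_0$ between projectives in $\md A$ and an element $\lambda$ of an extension $R'$ of $R$, let $M_\lambda$ be the $A\otimes_RR'$-module $\operatorname{Coker}(f+\lambda g)$.

\begin{prop}\label{pencil}
If $A$ is of infinite representation type, there are $f,g$ and $r$ such that each $A\otimes_RR^s$-module is isomorphic to $M_\lambda$ for at most $r$ residue classes of $\lambda\in R^s$.
\end{prop}
\begin{proof}
The algebra $A^s=A\otimes_RR^s$ is of infinite representation type. Indeed, each $X\in\md A$ is a summand of the restriction of $X\otimes_RR^s$. Each module in $\md A^s$ is defined over a finite extension, so its restriction is a direct sum of copies of one module in $\md A$.

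By \ref{sepclosed}, $A^s$ has infinitely many modules with presentations $P_1\to P_0$, for some fixed projectives $P_1,P_0$. Two maps $P_1\to P_0$ have isomorphic cokernels exactly when they lie in one orbit of $\Aut P_0\times\Aut P_1$. So \ref{line}, with $d=0$, gives $f,g$ over $A^s$.

They are defined over a finite \'etale extension $R_1$ of $R$. Restrict them to $A$. Since $R_1\otimes_RR^s$ is a product of copies of $R^s$, the new $M_\lambda$ has the old one as a direct summand, and its length is bounded. A module of bounded length has boundedly many summands up to isomorphism. So the property persists for a larger $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
(a) The $M_\lambda$ with $\lambda\in R$ give infinitely many modules of bounded length, hence infinitely many indecomposables of one length. By Smal\o's theorem \cite{Sm}, an artin algebra with one such length has infinitely many.

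(b) Let $\lambda$ range over the finite \'etale local extensions $R'$ of $R$. The length of $M_\lambda$ over $R'$ is bounded. So the indecomposable summands of the restrictions of the $M_\lambda$ to $A$ have bounded endolength. If there were only finitely many of them, say $X_1,\dots,X_n$, every $M_\lambda\otimes_{R'}R^s$ would be a module of bounded length in $\add\bigoplus_iX_i\otimes_RR^s$. This contradicts \ref{pencil}. Finally, by Crawley-Boevey's theorem \cite{CB}, an artin algebra with infinitely many finitely generated indecomposables of one endolength has a generic module.
\end{proof}

\section{Degrees of irreducible morphisms}\label{s5}

The following lemma replaces the covering functors of \cite{CLT11,CLT19}. For irreducible morphisms over perfect fields, it is contained in \cite[Thm.~B]{CLT19}. Its proof extends the mesh argument of \cite[1.2]{L92} to decomposable modules.

\begin{lem}\label{degree}
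Let $f\colon X\to Y$ lie in $\rad$, and let $n\geq0$. Assume that some $g\colon Z\to X$ satisfies $g\notin\rad^{n+1}$ and $fg\in\rad^{n+2}$. Then there is $f'\equiv f$ modulo $\rad^2$ such that the inclusion $\operatorname{Ker}f'\to X$ does not lie in $\rad^{n+1}$.
\end{lem}
\begin{proof}
We use induction on $n$. Let $\nu\colon E\to Y$ be the direct sum of the sink maps of the indecomposable summands of $Y$, and let $\mu\colon\tau Y\to E$ be its kernel. Write $f=\nu s$. If $s$ is not a section, it is radical on a non-zero summand of $X$. There $f$ lies in $\rad^2$, and we replace it by zero.

Otherwise we may write $E=X\oplus X_1$, $\nu=[f,f_1]$ and $\mu=[u,u_1]^t$. We have $fg=\nu h$ with $h\in\rad^{n+1}$, so $[g,0]^t-h=\mu p$ for some $p$. Then $p\notin\rad^n$, so $n\ge1$, and $u_1p\in\rad^{n+1}$. By induction, there is $u_1'\equiv u_1$ modulo $\rad^2$ whose kernel $i$ does not lie in $\rad^n$.

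Any morphism congruent to $\mu$ modulo $\rad^2$ has the form $w\mu$, with $w$ an automorphism congruent to $1$ modulo $\rad$. In particular it is a monomorphism. Write $[u,u_1']^t=w\mu$, and let $f'$ be the restriction of $\nu w^{-1}$ to $X$. Then $f'\equiv f$ modulo $\rad^2$ and $f'ui=0$. If $ui\in\rad^{n+1}$, the induction hypothesis applied to $w\mu$ and $i$ gives a morphism congruent to $\mu$ with non-zero kernel. This is impossible. So $ui\notin\rad^{n+1}$, and $ui$ factors through $\operatorname{Ker}f'$.
\end{proof}

\section{Algebras of finite representation type}\label{s6}

We count components by descending to a finitely generated residue field. This descent need not be separable, and the next lemma is designed to allow that.

\begin{lem}\label{descent}
Let $R_0\to R$ be a flat local morphism of self-injective commutative local artin rings. Let $A_0$ be an artin $R_0$-algebra and $A=A_0\otimes_{R_0}R$. If $\Gamma(A)$ has finitely many components, then so has $\Gamma(A_0)$.
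\end{lem}
\begin{proof}
For $X\in\md A$, let $s(X)$ be the set of indecomposables of $\md A_0$ that are direct summands of the restriction of $X$. This restriction has finite endolength. So it is a direct sum of copies of finitely many modules with local endomorphism rings \cite{CB}, and $s(X)$ is finite.

Let $\eta\colon0\to\tau N\to E\to N\to0$ be almost split in $\md A_0$. It remains almost split in the category of all $A_0$-modules \cite{Au}. Consider the two defects of the exact sequence $\eta\otimes R$:
\begin{align*}
\delta_*(X)&=\operatorname{Coker}\big(\Hom_A(E\otimes R,X)\to\Hom_A(\tau N\otimes R,X)\big),\\
\delta^*(X)&=\operatorname{Coker}\big(\Hom_A(X,E\otimes R)\to\Hom_A(X,N\otimes R)\big).
\end{align*}
By adjunction, $\delta_*(X)\ne0$ if and only if $\tau N\in s(X)$. The $R$-module $\omega=\Hom_{R_0}(R,R_0)$ is injective, hence free, and $\Hom_{A_0}(X,-)\cong\Hom_A(X,-\otimes R)\otimes_R\omega$ on $\md A_0$. So $\delta^*(X)\ne0$ if and only if $N\in s(X)$. The defect formula $D\delta^*(X)\cong\delta_*(\tau X)$ of \cite[IV.4.1]{ARS} now gives
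\begin{equation}\label{tau}
N\in s(X)\iff\tau N\in s(\tau X).
\end{equation}

Let $\mathcal C$ be a component of $\Gamma(A_0)$ without projectives or injectives. Let $\mathcal S$ be the set of indecomposable $X\in\md A$ such that $s(X)$ meets $\mathcal C$. It is non-empty, as it contains a summand of $N\otimes R$ for $N\in\mathcal C$. It contains no projective or injective, and it is stable under $\tau^{\pm1}$ by \eqref{tau}.

Let $0\to\tau Z\to Y\to Z\to0$ be almost split in $\md A$, with a summand of $Y$ in $\mathcal S$. We claim that $Z\in\mathcal S$. Choose $\eta$ in $\mathcal C$ with $\delta_*(Y)\ne0$. If $Z$ is a summand of a term of $\eta\otimes R$, the claim follows from Azumaya's theorem. Otherwise $\Hom_A(T,-)$ is exact on the sequence for each of the three terms $T$ of $\eta\otimes R$. Then the length of $\delta_*(Y)$ is the sum of the lengths of $\delta_*(Z)$ and $\delta_*(\tau Z)$, and again $Z\in\mathcal S$.

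So either $\mathcal S$ is a union of components, or it contains a summand of $\rad A$ or of $DA/\soc DA$. Let $X$ be the direct sum of these two modules and of one module from each component of $\Gamma(A)$. Then every such $\mathcal C$ meets the finite set $s(X)$.
\end{proof}

\begin{prop}\label{components}
If $A$ is of infinite representation type, then $\Gamma(A)$ has exactly $\max(\aleph_0,|k|)$ components.
\end{prop}
\begin{proof}
There are at most $\max(\aleph_0,|k|)$ modules in $\md A$. If $k$ is uncountable, \ref{pencil} gives $|k|$ indecomposables, and each component is countable. So it suffices to find infinitely many components.

By Cohen's structure theorem, we may replace $R$ by a coefficient ring. Thus $R=k$, or $R=C/p^nC$ with $C$ a complete discrete valuation ring with uniformizer $p$. Every finite subset of $R$ lies in a subring $R_0$ of the same kind, over which $R$ is flat and whose residue field $k_0$ is finitely generated. This is clear for a field. In the second case, lift a $p$-basis of $k$ to elements $b_i$. By successive approximation, each element of $R$ is an integral polynomial in the $b_i$ and in powers $y^{p^n}$, and $y^{p^n}$ depends only on the residue of $y$. Let $k_0$ be generated by the residues of the finitely many $b_i$ and $y$ that are needed. These residues of the $b_i$ extend to a $p$-basis of $k_0$, which is a separating transcendence basis over $\mathbb F_p$. Lifting it, by the $b_i$ where they are given, and applying Hensel's lemma gives $R_0$.

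Take $f,g,r$ as in \ref{pencil}. Write $A$ as a direct sum of cyclic $R$-modules, and choose $R_0$ large enough that $A=A_0\otimes_{R_0}R$ and $f,g$ are defined over $A_0$. By \ref{descent}, it suffices to show that $\Gamma(A_0)$ has infinitely many components.

For an indecomposable $X\in\md A_0$, let $n(X)$ be the dimension over $k_0$ of $\End X/\rad\End X$. There is a constant $c$ such that source and sink maps multiply lengths by at most $c$. Let $X\to Y$ be an arrow of $\Gamma(A_0)$. Let $a$ be the multiplicity of $X$ in the sink map of $Y$, and $b$ that of $Y$ in the source map of $X$. Comparing lengths gives $ab\le c^2$. Also $a\,n(X)=b\,n(Y)$, both being the dimension of $\rad(X,Y)/\rad^2(X,Y)$. So the set of primes greater than $c^2$ that divide $n(X)$ is constant on each component. It remains to show that arbitrarily large primes occur.

Let $\ell>r$ be prime. The algebraic closure of the prime field in $k_0$ is a finite field or a number field. Hence $k_0$ has a cyclic extension $k_\ell$ of degree $\ell$. Lift it to a Galois extension $R_0\subseteq R_\ell\subseteq R^s$, with group generated by $\sigma$. Let $\lambda\in R_\ell$ lift a generator of $k_\ell$. The conjugates $M_{\sigma^i\lambda}$ of the $A_0\otimes R_\ell$-module $M_\lambda$ are not all isomorphic, by \ref{pencil}. So some indecomposable summand $N$ of $M_\lambda$ has $\ell$ non-isomorphic conjugates.

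The restriction $X$ of $N$ to $A_0$ satisfies $X\otimes R_\ell\cong\bigoplus_i\sigma^iN$. A non-zero summand of $X$ extends to a $\sigma$-invariant summand of this module, so $X$ is indecomposable. As $R_\ell$ acts on $X$, the field $k_\ell$ embeds in $\End X/\rad\End X$. Thus $\ell$ divides $n(X)$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{A}]
Assume (a). Then $\Gamma(A)$ is connected and $\rad$ is nilpotent \cite{ARS}. So (f) holds, and (f) implies (g). If $f$ is as in (d), the inclusion $i$ of its kernel lies in $\rad^n\setminus\rad^{n+1}$ for some $n$, and $fi=0$. So (d) holds, and (d) implies (c).

Assume (c). Let $I$ be a non-simple indecomposable injective, and let $f\colon I\to I/\soc I$ have left degree $n$. Since $f$ is a source map, the morphism $f'$ of \ref{degree} is $f$ followed by an automorphism. So $\soc I\to I$ does not lie in $\rad^{n+1}$. We now argue as in \cite[Sect.~4]{CLT11}. If $X$ is indecomposable and contains a copy of $\soc I$, this inclusion factors through some $X\to I$, which is not in $\rad^{n+1}$ either. So $\Gamma(A)$ has a path of length at most $n$ from $X$ to $I$. An indecomposable containing a simple injective module is equal to it. By local finiteness, (a) holds.

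Dually, (a), (b) and (e) are equivalent. Finally, \ref{components} shows that (g) implies (a), and gives the number of components.
\end{proof}

\end{document}
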